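\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[margin=1.3in]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Bl}{\mathfrak{B}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Exp}{\mathbf{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hn}[1]{\llbracket #1\rrbracket}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
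\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Synchronisation by noise for the vector-valued\\ stochastic quantisation equation in dimensions $2$ and $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the stochastic quantisation equation of the $O(N)$ linear sigma model synchronises exponentially fast, at a rate independent of the volume, once $N$ is large enough. Neither the coupling nor the noise has to be small. In two dimensions every mass and every external field is allowed. In three dimensions we exclude only the half-line on which the $N=\infty$ model is critical or has coexisting phases. The equation has no comparison principle. Its place is taken by a bound on the response to the noise, which follows from adaptedness and from coming down from infinity.

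\medskip\noindent\textbf{MSC 2020}: 60H17, 37H15, 81T08
\end{abstract}

\tableofcontents

\section{Introduction}

This article establishes synchronisation by noise for a system of singular SPDEs, the stochastic quantisation equation of the $O(N)$ linear sigma model in dimension $d=2$ and $3$,
\begin{equation}\label{eq:main}
\begin{cases}
(\partial_t-\Delta)u=-\big(|u|^2-\infty+\mu\big)u+h+\sqrt2\,\xi & \text{on }(0,\infty)\times\TT^d_M,\\
u|_{t=0}=f .
\end{cases}
\end{equation}
Here $u$ takes values in $\RR^N$, $|u|^2=\frac1N\sum_iu_i^2$, and the components of $\xi$ are independent space-time white noises. The mass $\mu\in\RR$ and the external field $h\in\RR^N$ are constants, and $\TT^d_M$ is the torus of side $M$. The renormalisation is fixed in \eqref{eq:counter} below in such a way that, for $d=3$, the critical mass at $N=\infty$ is $\mu=0$. Our main result reads as follows.

\begin{theorem}\label{thm:main}
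Let $d\in\{2,3\}$, $\mu\in\RR$ and $H\ge0$. If $d=3$ and $H=0$, assume that $\mu>0$. There exist $N_0,M_0,t_0,\lambda_*>0$ such that for all $N\ge N_0$, $M\ge M_0$, $|h|=H$, $t\ge t_0$ and $p\ge1$ the solutions of \eqref{eq:main} satisfy
\begin{equation}\label{eq:sync}
\sup_{f_1,f_2\in\C^{-3/5}}\ \sup_{x\in\TT^d_M}\Big(\Exp\|u(t;f_2)-u(t;f_1)\|^p_{L^\infty(B_1(x))}\Big)^{\frac1p}\lesssim_p\ee^{-\frac{\lambda_*}{p}t}.
\end{equation}
The rate and the implicit constant are independent of $N$ and $M$.
\end{theorem}

Theorem \ref{thm:main} is deduced from a finite-size criterion for synchronisation, Theorem \ref{thm:frame}, which uses no order structure.

The effect is due to the noise: for $\mu<0$ and $h=0$ the deterministic equation has a whole sphere of equilibria. It is also due to the number of components. For $N=1$ and $h=0$ the phase transition rules out a volume-independent rate when $\mu$ is very negative, already for $d=2$.

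The proof is local and allows arbitrary adapted boundary values. We therefore obtain a ``one force, one solution'' principle on the whole space.

\begin{corollary}\label{cor:attr}
Under the assumptions of Theorem \ref{thm:main}, let $\xi$ be white noise on $\RR\times\RR^d$. There is a stationary solution $\{\eta(t)\}_{t\in\RR}$ on $\RR^d$, measurable with respect to the past of $\xi$, such that every solution $u$ on $[0,T]\times[-T,T]^d$, $T\ge t_0$, satisfies
\[
\Big(\Exp\|u(T)-\eta(T)\|^p_{L^\infty(B_1(0))}\Big)^{\frac1p}\lesssim_p\ee^{-\frac{\lambda_*}{p}T}.
\]
Every stationary solution on $\RR^d$ has the fixed-time law of $\eta(0)$, and this law is Euclidean invariant.
\end{corollary}

The mechanism is easiest to see formally at $N=\infty$. The gap equation
\begin{equation}\label{eq:gap}
m^2=\mu+H^2m^{-4}+\mathsf G(m),\qquad
\mathsf G(m)=\begin{cases}-\frac1{2\pi}\log m,& d=2,\\ -\frac1{4\pi}m,& d=3,\end{cases}
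\end{equation}
has a root $m>0$ exactly under the assumptions of Theorem \ref{thm:main}, and the root is unique. Set $\LL=\partial_t-\Delta+m^2$. The stationary Gaussian process given by $\LL X=h+\sqrt2\xi$ solves the limiting equation. Any other solution satisfies $(\LL+\sigma)u=h+\sqrt2\xi$ with the scalar potential $\sigma=|u|^2-|X|^2$, and Kato's inequality gives
\[
(\LL+\tfrac12\sigma)\,|u-X|\le0 .
\]
The potential $\sigma$ has no sign and need not be small. However, pairing $u$ with a vector $\xi(g)\in\RR^N$ produces a bounded solution of $(\LL+\sigma)\R=\sqrt2g$, and by adaptedness $\R$ vanishes before the support of $g$. Hence the propagator of $\LL+\sigma$ grows at most polynomially. That of $\LL$ decays exponentially, and so, by the Cauchy--Schwarz inequality, does that of $\LL+\frac12\sigma$. Thus all solutions approach $X$, and near $X$ the equation contracts. We turn this into an estimate on large space-time blocks which holds with high probability at finite $N$, and then iterate it.

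We next describe related work. Gess and Tsatsoulis \cite{GT20} proved uniform synchronisation for \eqref{eq:main} with $N=1$ on a fixed torus, building on the theory of order-preserving systems in \cite{FGS17b,BS20}. Their paper is our starting point. In \cite{GT24} they named the vector-valued nonlinearity and renormalisation as the two obstacles posed by models such as \eqref{eq:main}. They overcame the first for $d=1$, small noise and a sufficiently small torus, using Lyapunov exponents and the criteria of \cite{FGS17a}.

In infinite volume, Duch, Hairer, Yi and Zhao \cite{DHYZ25} proved exponential synchronisation for $\Phi^4_3$ at small coupling, equivalently at large $\mu$, and noted that their method extends to the $O(N)$ model in that regime. See \cite[Appendix D]{DG26} for a fractional model, and \cite{RA26} for singular equations with strong damping. For $N=1$, convergence in law up to the critical point was shown in \cite{BDW25,PW26} by means of a log-Sobolev inequality.

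The large $N$ limit of \eqref{eq:main} was studied in \cite{SSZZ22,SZZ22}, where the results on invariant measures require a large mass. Mass generation at large $N$ goes back to \cite{Ku80,Ko99}. For the planar continuum measure at $N=\infty$ and any coupling see \cite{DS26}, and for the planar lattice spin model with $N\ge3$ see \cite{OAI26,DHY26}. These results concern laws. Without a comparison principle they do not say whether two solutions driven by the same noise approach each other. To our knowledge, Theorem \ref{thm:main} is the first synchronisation result for \eqref{eq:main} with $N>1$ outside the regime of small coupling.

Our technical tools are borrowed. The local estimates rest on paracontrolled calculus \cite{GIP15,CC18,MW17} and on the diagram bounds of \cite{MWX17}. The a priori bound is a version, uniform in $N$, of the space-time localisation of Moinat and Weber \cite{MW20}, obtained by rescaling as in \cite{CG25}. The iteration is a Peierls argument of the usual kind.

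It remains to say what we mean by a solution. Let $\xi_\eps=\rho_\eps*\xi$, where $\rho$ is a smooth radial mollifier in space supported in the unit ball. Let $\mathsf P^m$ be the kernel of $(\partial_t-\Delta+m^2)^{-1}$, and $\Gamma^m_\eps$ the space-time covariance of one component of $\sqrt2\,\mathsf P^m*\xi_\eps$ on $\RR\times\RR^d$. Put $C_\eps=\Gamma^1_\eps(0)$ if $d=2$, $C_\eps=\Gamma^0_\eps(0)$ if $d=3$, and
\begin{equation}\label{eq:counter}
\mathfrak c_\eps=\Big(1+\frac2N\Big)C_\eps-\frac{6(N+2)}{N^2}\int\mathsf P^1(\Gamma^1_\eps)^2 .
\end{equation}
Note that $\Gamma^m_\eps(0)-C_\eps\to\mathsf G(m)$ as $\eps\to0$. By \cite{Ha14,BCCH21}, the solutions of
\begin{equation}\label{eq:moll}
(\partial_t-\Delta)u_\eps=-\big(|u_\eps|^2-\mathfrak c_\eps+\mu\big)u_\eps+h+\sqrt2\,\xi_\eps
\end{equation}
on $\TT^d_M$ with initial value $\rho_\eps*f$ converge in probability up to a possible explosion time. The limit is $u(\cdot\,;f)$, and our estimates exclude explosion. On a subset of $\RR\times\RR^d$, a \emph{solution} is a process $u$ with the following property. On each compact cylinder in its domain there are adapted classical solutions $u_{\eps_k}$ of \eqref{eq:moll}, with $\eps_k\to0$, such that $u_{\eps_k}(t)\to u(t)$ in probability as distributions, for each $t$. No boundary condition is prescribed, and the filtration may be any one for which $\xi$ is a white noise. This includes all limits in probability of periodic solutions.

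\subsection{Notation and conventions}

We write $\HH$ for $\RR^N$ with the scalar product $\ip ab=\frac1N\sum_ia_ib_i$, and $a\otimes b$ for the operator $y\mapsto\ip by\,a$. Operators carry the operator norm, and scalars are identified with multiples of the identity. For $z=(t,x)$ let $Q_r(z)=[t-r^2,t]\times(x+[-r,r]^d)$ and $Q_r=Q_r(0)$.

The space $\C^\alpha$ is the Besov--H\"older space $B^\alpha_{\infty,\infty}$; for initial conditions we take the closure of the smooth functions. For $f$ on $I\times\RR^d$ we set $\|f\|_\alpha=\sup_{t\in I}\|f(t)\|_{\C^\alpha}$. For $\alpha\in(0,1)$, $\hn f_{\alpha;Q}$ is the supremum norm plus the parabolic H\"older seminorm on $Q$, and $Q$ is omitted if it is the whole domain. We fix
\[
\kappa=\tfrac1{100},\qquad s=\tfrac{11}{20},
\]
so that $\C^{-s}$ can be multiplied by $\C^{3/5}$. The Littlewood--Paley blocks are $\Delta_j$, and $fg=f\prec g+f\circ g+f\succ g$ is Bony's decomposition, where $f$ carries the high frequencies in $f\succ g$.

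The paraproduct, commutator and Schauder estimates of \cite{GIP15,CC18,MW17} use only convolution with scalar kernels, associativity and the bound $|fg|\le|f||g|$. They therefore hold for vector- and operator-valued functions with constants independent of $N$. No constant below depends on $N$, $M$ or $\eps$.

\section{General framework}

Let $\OO$ be $[0,T]\times\TT^d_M$ or $[0,T]\times[-T,T]^d$, and let $D:\OO\to[0,\infty)$ be a random continuous function. In the application $D$ is the distance between two solutions.

Fix an integer $R\ge2$ and a dyadic $r_0\le1$. A \emph{block} is a cell of the grid $(T+R^2\ZZ)\times(R\ZZ)^d$. For dyadic $r\in[r_0,1]$, an \emph{$r$-box} is a cell of $(T+r^2\ZZ)\times(r\ZZ)^d$. Cells are half-open and contain their final time. On the torus we assume $M\ge 8R$ and shrink all spatial meshes by a common factor in $[\frac12,1]$ so that they divide $M$. For a block $\Bl$ we fix a corner $z_\Bl$ at its final time, and we call $\Bl$ \emph{interior} if $Q_{2R}(z_\Bl)\subset\OO$.

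Every box and every interior block is randomly labelled good or bad. We assume the following for some $K\ge1$ and $\tau,\theta,\mathfrak p\in(0,1)$.

\begin{assumption}\label{ass:box}
If $z=(t,x)$ lies in a good $r$-box and $Q_{2r}(z)\subset\OO$, then $D(z)\le K/r$ and
\[
D(z)\le\max\Big\{2D(t-\tau r^2,x),\ \tfrac12\sup_{Q_r(z)}D\Big\}.
\]
\end{assumption}

\begin{assumption}\label{ass:boxprob}
Any $k$ distinct $r$-boxes are all bad with probability at most $(K\ee^{-1/(Kr)})^k$.
\end{assumption}

\begin{assumption}\label{ass:block}
If $z$ lies in a good block, then $D(z)\le K$ and $D(z)\le\theta\sup_{Q_R(z)}D$.
\end{assumption}

\begin{assumption}\label{ass:blockprob}
Any $k$ distinct interior blocks are all bad with probability at most $\mathfrak p^k$.
\end{assumption}

Let $\Omega_0$ be the event that all $r_0$-boxes meeting $\OO$ are good.

\begin{theorem}\label{thm:frame}
There is $\theta=\theta(d)$ with the following property. For all $K,\tau,R$ there exist $\mathfrak p,\lambda_*,t_0>0$ such that Assumptions \ref{ass:box}--\ref{ass:blockprob} imply, for $T\ge t_0$ and $p\ge1$,
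\[
\Exp\Big[\mathbf 1_{\Omega_0}\sup_{Q_1(T,0)}D^p\Big]\lesssim_p\ee^{-\lambda_*T}.
\]
All constants are independent of $r_0$ and $M$.
\end{theorem}

\begin{proof}
\textit{Step 1}: Let $S_\Bl$ be the number of bad boxes, of all sizes, in the block $\Bl$. We claim that for every $q>0$ and every finite set $\A$ of blocks,
\begin{equation}\label{eq:expmom}
\Exp\exp\Big(q\sum_{\Bl\in\A}S_\Bl\Big)\le C_q^{|\A|}.
\end{equation}
A block contains $n_k=(2^kR)^{d+2}$ boxes of size $2^{-k}$. Let $S^{(k)}$ count the bad ones in $\A$, and put $p_k=K\ee^{-2^k/K}$. Writing $\ee^{q'S^{(k)}}=\prod(1+(\ee^{q'}-1)\mathbf 1_{\rm bad})$ and expanding, we get $\Exp\ee^{q'S^{(k)}}\le\exp(|\A|n_kp_k\ee^{q'})$ from Assumption \ref{ass:boxprob}. H\"older's inequality with exponents $(k+1)(k+2)$ gives \eqref{eq:expmom}, because $\sum_kn_kp_k\ee^{q(k+1)(k+2)}<\infty$.

From now on we work on $\Omega_0$. Let $r(z)$ be the largest $r$ for which the $r$-box containing $z$ is good. Then $r(z)\ge2^{-S_\Bl}$ for $z\in\Bl$, and therefore
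\begin{equation}\label{eq:crude}
D\le K2^{S_\Bl}\quad\text{on every interior block }\Bl .
\end{equation}

\textit{Step 2}: Starting from $z_0\in Q_1(T,0)$ we build a path $z_0,z_1,\dots$, which stops when it leaves the interior blocks. If $z_i$ lies in a good block, we choose $z_{i+1}\in Q_R(z_i)$ with $D(z_i)\le\theta D(z_{i+1})$. Otherwise we apply Assumption \ref{ass:box} with $r=r(z_i)$. It gives either a point $z_{i+1}\in Q_r(z_i)$ with $D(z_i)\le\frac12D(z_{i+1})$, or a \emph{doubling step}, which goes back in time by $\tau r^2$ and satisfies $D(z_i)\le2D(z_{i+1})$.

Time never increases along the path. A doubling step with $r<1$ starts in a bad $2r$-box, and each such box accounts for at most $1+4/\tau$ of them. So at most $C(R^2+S_\Bl)$ doubling steps start in $\Bl$. If the path never stops, then $D(z_0)=0$, since $D$ is bounded.

If it stops, cut it at its last point in an interior block and apply there \eqref{eq:crude}, or the bound $D\le K$ if that block is good. Let $\A$ be the set of blocks visited. Each good block of $\A$, except possibly the last, contributes a factor $\theta$. Hence
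\[
D(z_0)\le K\theta^{-1}\prod_{\Bl\in\A}\Big(\theta+\ee^{C(R^2+S_\Bl)}\mathbf 1_{\{\Bl\text{ bad}\}}\Big).
\]
For a fixed set $\A$ we expand the product and use the Cauchy--Schwarz inequality, \eqref{eq:expmom} and Assumption \ref{ass:blockprob}. The expectation of the product is at most $(\theta+C'\sqrt{\mathfrak p})^{|\A|}$, where $C'=C'(K,\tau,R)$.

Consecutive points of the path lie in equal or touching blocks. Thus $\A$ is connected and meets $Q_1(T,0)$, and $|\A|\gtrsim T/R^2$ for large $T$. There are at most $C_d^k$ such sets of cardinality $k$. We take $\theta=1/(4C_d)$ and $C'\sqrt{\mathfrak p}\le\theta$ and sum over $\A$. This proves the claim for $p=1$. For general $p$ we write $D^p=D^{1/2}D^{p-1/2}$, use the Cauchy--Schwarz inequality with \eqref{eq:expmom} and \eqref{eq:crude}, and halve $\lambda_*$.
\end{proof}

\section{Applications to the vector-valued stochastic quantisation equation}

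Throughout, $m$ is the root of \eqref{eq:gap} and $\LL=\partial_t-\Delta+m^2$. Locally, \eqref{eq:moll} and its rescalings take the form
\begin{equation}\label{eq:E}
\LL(u-X)=-\big(|u|^2-b+c+a\big)u+f_0 ,
\end{equation}
with constants $a,b,c\in\RR$ and $f_0\in\HH$. The function $X:I\times\RR^d\to\HH$ is \emph{regular}, by which we mean continuous in time and smooth in space with bounded derivatives. We set $W=|X|^2-b+2X\otimes X$, and we are given regular $\chi$ and $\Psi$ with
\[
\LL\chi=W,\qquad\LL\Psi=(|X|^2-b)X .
\]
More generally, a \emph{potential} is any triple $\bW=(W,\chi,c)$ of two regular operator-valued functions and a real number. Its size is
\[
\|\bW\|=\|W\|_{-1-\kappa}+\|\chi\|_{1-\kappa}+\sup|(\partial_t-\Delta)\chi-W|+\|W\circ\chi-c\|_{-\kappa},
\]
and $\|\bW-\bar\bW\|$ is defined by taking differences in each of the four terms. With $\Pi=\ip X\Psi+X\otimes\Psi+\Psi\otimes X$, the data $\bX$ of \eqref{eq:E} are measured by
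\begin{align*}
\|\bX\|&=\|X\|_{-\frac12-\kappa}+\|\bW\|+|a|,\\
[\bX]&=\hn\Psi_{\frac14}+\|\Psi\|_{\frac12-\kappa}+\|\ip X\Psi\|_{-s}+\|X\otimes\Psi\|_{-s}\\
&\quad+\|\Pi\Psi\|_{-s}+\|W\circ\Psi-cX\|_{-s}+\|aX-f_0\|_{-s}.
\end{align*}
For large $N$ the first quantity will be bounded and the second small.

The \emph{remainder} of a solution $u$ is $Y_u=u-X+\Psi$. We shall repeatedly use that two solutions $u,v$ of \eqref{eq:E} satisfy
\begin{equation}\label{eq:diff}
\big(\LL+a+c+W+U(X;u-X,v-X)\big)(u-v)=0,
\end{equation}
where, writing $A=\frac12(\Phi+\Phi')$ and $\sigma(X;\Phi)=2\ip X\Phi+|\Phi|^2$,
\[
U(X;\Phi,\Phi')=\tfrac12\sigma(X;\Phi)+\tfrac12\sigma(X;\Phi')+2\big(X\otimes A+A\otimes X+A\otimes A\big).
\]
This is the identity $|u|^2u-|v|^2v=\frac12(|u|^2+|v|^2)(u-v)+\frac12\ip{u+v}{u-v}(u+v)$.

The next two propositions are proved in Appendices \ref{app:det} and \ref{app:stoch}.

\begin{proposition}\label{prop:det}
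Let $B\ge1$ and $\|\bX\|\le B$.
\begin{enumerate}[i.]
\item Let $I=[-T-1,0]$. If $[\bX]$ is small enough in terms of $B$ and $T$, then \eqref{eq:E} has a solution $u^0$ on $[-T,0]\times\RR^d$ with $\hn{Y_{u^0}}_{3/4}\lesssim_{B,T}[\bX]$.
\item Let $I=[-5,0]$. There is $\varpi(B)>0$ such that, if $[\bX]\le\varpi(B)$, all classical solutions $u,v$ of \eqref{eq:E} on $Q_2$ satisfy
\[
\hn{Y_u}_{\frac34;Q_1}\lesssim_B1,\qquad\hn{u-v}_{\frac34;Q_{1/2}}\lesssim_B\sup_{Q_1}|u-v| .
\]
\end{enumerate}
\end{proposition}

For white noise on $\RR\times\TT^d_L$, $L\ge1$, and $\eps\in(0,1]$, let $Z=\sqrt2\LL^{-1}\xi_\eps$, and let $\Gamma$ be the covariance of one component. For $\varphi\in\HH$ and $\nu\in(0,1]$ the \emph{Gaussian data} $\bX_\eps$ are given by
\begin{equation}\label{eq:gauss}
X=\varphi+\nu Z,\qquad b=|\varphi|^2+\nu^2\Big(1+\frac2N\Big)\Gamma(0),\qquad c=\nu^4\,\frac{6(N+2)}{N^2}\int\mathsf P^m\Gamma^2,
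\end{equation}
with the stationary choices of $\chi$ and $\Psi$.

\begin{proposition}\label{prop:stoch}
Let $a=0$, $f_0=0$, and fix $L$ and a bounded interval $I$.
\begin{enumerate}[i.]
\item Let $\varphi=0$. For each $\varpi>0$ there is $K$ such that $\Prob(\|\bX_\eps\|+[\bX_\eps]>\varpi)\le K\ee^{-1/(K\nu^2)}$ for all $N,\eps,\nu$.
\item Let $\nu=1$ and fix $|\varphi|$. As $N\to\infty$, uniformly in $\eps$, we have $[\bX_\eps]\to0$ in probability and $\Prob(\|\bX_\eps\|>B_*)\to0$. Here $B_*$ depends on $m$ and $|\varphi|$ but not on $L$ or $I$.
\item In the setting of ii., $\|X_\eps-X_\delta\|_{-\frac12-\kappa}+\|\bW_\eps-\bW_\delta\|\to0$ in probability as $\eps,\delta\to0$, uniformly in $N$.
\end{enumerate}
\end{proposition}

We come to the core of the argument. Fix a smooth $g\ge0$ supported in $[0,1]\times[-1,1]^d$ such that $\sum_{y\in\ZZ^d}g(t,x-y)=\bar g(t)$ and $\int\bar g=1$. For $j=(t_j,x_j)\in\ZZ^{1+d}$ put $g_j=g(\cdot-j)$. The following Liouville theorem concerns scalar functions on $(-\infty,0]\times\RR^d$.

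\begin{lemma}\label{lem:liouville}
Let $\|\sigma\|_{-s}<\infty$. Suppose that for each $j$ with $t_j\le-2$ there is $\R_j$ such that
\[
(\LL+\sigma)\R_j=\sqrt2\,g_j,\qquad\R_j(t_j,\cdot)=0,\qquad\sup_j\hn{\R_j}_{\frac34}<\infty .
\]
If $w\ge0$, $\hn w_{3/4}<\infty$ and $(\LL+\frac12\sigma)w\le0$ as distributions, then $w=0$.
\end{lemma}

\begin{proof}
Let $S^\sigma(t,t')$ be the propagator of $\LL+\sigma$. For smooth $\sigma$ it is given by the Feynman--Kac formula. So it preserves positivity, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\big(S^{\sigma/2}(t,t')1\big)^2\le\ee^{-m^2(t-t')}\,S^\sigma(t,t')1 .
\end{equation}
Conjugation by $\ee^{\pm x_i}$ adds only constant lower order coefficients. Since $s<1$, the Schauder and product estimates give
\begin{equation}\label{eq:offdiag}
S^\sigma(t,t')\,\ee^{\pm x_i}\le\ee^{C(1+t-t')}\ee^{\pm x_i},
\end{equation}
with $C$ depending only on $\|\sigma\|_{-s}$. These facts pass to our $\sigma$ by mollification at parabolic scale $\delta\to0$. So do Duhamel's formula for $\R_j$ and the comparison principle for $w$, because $(\sigma f)_\delta-\sigma_\delta f_\delta=O(\delta^{3/4-s})$ uniformly whenever $\hn f_{3/4}<\infty$.

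Fix $(t,x)$ and a large integer $k$. For each $j$ with $t_j=-k$,
\[
0\le\int\big[S^\sigma(t,t')g_j(t')\big](x)\,\dd t'=2^{-1/2}\R_j(t,x)\lesssim1 .
\]
We use this for the $O(k^{2d})$ indices with $|x_j-x|_\infty\le k^2$. By \eqref{eq:offdiag}, the others contribute $O(\ee^{Ck-k^2})$ in total. Thus $\int\bar g(t'+k)[S^\sigma(t,t')1](x)\,\dd t'\lesssim k^{2d}$, and some $t'\in[-k,-k+1]$ satisfies $[S^\sigma(t,t')1](x)\lesssim k^{2d}$. Comparison and \eqref{eq:CS} give $w(t,x)\lesssim k^d\ee^{-m^2(t-t')/2}\sup w$, which tends to $0$ as $k\to\infty$.
\end{proof}

We now state a finite version of this. Fix $B$. For an integer $n\ge2$ let $I=[-4n^2-1,0]$, and let $J_n$ be the set of $j$ with $j+[0,1]\times[-1,1]^d\subset Q_{2n}$. Choose $\varpi_n\le\min\{\frac1n,\varpi(B)\}$ so small that $[\bX]\le\varpi_n$ gives $\hn{Y_{u^0}}_{3/4}\le\frac1n$ in Proposition \ref{prop:det}.i. Let $u,v$ be classical solutions of \eqref{eq:E} on $Q_{2n}$. We impose the following conditions, which involve a further regular function $\bar X$, a potential $\bar\bW$ and vectors $e_j\in\HH$.
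\begin{enumerate}[(G1)]
\item $\|\bX\|\le B$, $|a|\le\frac1n$ and $[\bX]\le\varpi_n$.
\item $\|X-\bar X\|_{-\frac12-\kappa}+\|\bW-\bar\bW\|\le\frac1n$, and $\bar W+\bar c=2\bar X\otimes\bar X+\bar q$ with $\sup|\bar q|\le\frac1n$.
\item For $j\in J_n$ we have $|e_j|\le B$ and $\hn{\ip{\bar X}{e_j}-\zeta_j}_{3/4;Q_{2n}}\le\frac1n$, where $\zeta_j=\sqrt2\LL^{-1}g_j$.
\item For $j\in J_n$, $x\in\frac1n\ZZ^d\cap[-2n,2n]^d$ and $\Phi\in\{u-X,v-X\}$,
\[
|\ip{\Phi(t_j,x)}{e_j}|\le\tfrac1n|\Phi(t_j,x)| .
\]
\end{enumerate}

\begin{proposition}\label{prop:contr}
For all $B\ge1$ and $\theta>0$ there is $n$, independent of $N$, such that (G1)--(G4) imply
\[
|u-v|(z)\le\theta\sup_{Q_n(z)}|u-v|\qquad\text{for all }z\in Q_n .
\]
\end{proposition}

\begin{proof}
Otherwise there is a counterexample for every $n$, at a point $z_n$. We move $z_n$ to the origin, so that the domains exhaust $(-\infty,0]\times\RR^d$. Along a subsequence this shifts the grid of indices $j$ by a convergent vector, which we suppress. We also suppress $n$ and pass to subsequences freely. The space $\HH$ changes with $n$, but we only take limits of scalar quantities. By Proposition \ref{prop:det}.ii., the remainders are bounded in $\hn\cdot_{3/4}$ on unit cylinders, with a constant independent of the cylinder.

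\textit{Step 1}: We replace the singular potential by a regular one. Let $(u,u')$ be one of the pairs $(u,u^0)$ and $(u,v)$. Let $D$ be a multiple of $u-u'$ which is locally bounded uniformly in $n$. By Proposition \ref{prop:det}.ii.\ it is then locally bounded in $\hn\cdot_{3/4}$. Write
\[
\sigma_n=\sigma(\bar X;Y_u),\qquad\sigma_n'=\sigma(\bar X;Y_{u'}),\qquad V=\bar X+\tfrac12(Y_u+Y_{u'}).
\]
Fix compactly supported cutoffs $\vartheta,\vartheta'$ with $\vartheta'=1$ on the support of $\vartheta$. By \eqref{eq:diff},
\[
\big(\LL+W+c+\vartheta'[a+U(X;u-X,u'-X)]\big)(\vartheta D)=F,
\]
where $F=D(\partial_t+\Delta)\vartheta-2\,\mathrm{div}(D\nabla\vartheta)$ is bounded in $\|\cdot\|_{-s}$. Let $\bar D$ vanish in the distant past and solve
\[
\big(\LL+\bar W+\bar c+\vartheta'[U(\bar X;Y_u,Y_{u'})-\bar q]\big)\bar D=F .
\]
By (G1) and (G2), the two square brackets differ by $o(1)$ locally in $\|\cdot\|_{-s}$. The stability statement of Lemma \ref{lem:linear} gives $\hn{\bar D-\vartheta D}_{3/4}\to0$. In the interior of $\{\vartheta=1\}$ we have
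\begin{equation}\label{eq:barD}
\Big(\LL+\tfrac12(\sigma_n+\sigma_n')+2\,V\otimes V\Big)\bar D=0 .
\end{equation}
The coefficients are continuous and $V\otimes V\ge0$. Kato's inequality therefore gives
\begin{equation}\label{eq:kato}
\Big(\LL+\tfrac12(\sigma_n+\sigma_n')\Big)|\bar D|\le0 .
\end{equation}

\textit{Step 2}: We show that $Y_u\to0$. Take $u'=u^0$ and $D=u-u^0=Y_u-Y_{u^0}$. Then $Y_{u^0}\to0$ in $\hn\cdot_{3/4}$ and $\sigma'_n\to0$ in $\|\cdot\|_{-s}$. We may assume that $\sigma_n\to\sigma$ weakly, with $\|\sigma\|_{-s}<\infty$, and that
\[
|Y_u|\to w,\qquad\ip{Y_u}{e_j}\to y_j
\]
locally in $\hn\cdot_{3/5}$. The limits are bounded in $\hn\cdot_{3/4}$, uniformly in $j$. Since $s<\frac35$, products pass to the limit, and \eqref{eq:kato} yields $(\LL+\frac12\sigma)w\le0$.

Next we pair \eqref{eq:barD} with $e_j$:
\[
\LL\ip{\bar D}{e_j}=-\tfrac12(\sigma_n+\sigma_n')\ip{\bar D}{e_j}-2\ip V{\bar D}\ip V{e_j}.
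\]
We have $2\ip VD=\sigma_n-\sigma_n'$ exactly, and $\ip V{e_j}\to\zeta_j+\frac12y_j$ by (G3). Hence
\[
\LL y_j=-\tfrac12\sigma y_j-\sigma(\zeta_j+\tfrac12y_j),
\]
so $\R_j=y_j+\zeta_j$ solves $(\LL+\sigma)\R_j=\sqrt2g_j$. By (G4), the H\"older bound on $Y_u$ and $\Psi\to0$, we get $y_j(t_j,\cdot)=0$. Clearly $\zeta_j(t_j,\cdot)=0$. Lemma \ref{lem:liouville} now shows that $w=0$.

By interpolation $Y_u\to0$ locally in $\hn\cdot_{3/5}$, so $\sigma(\bar X;Y_u)\to0$ locally in $\|\cdot\|_{-s}$. The same argument applies to $v$.

\textit{Step 3}: Take $u'=v$ and $D=(u-v)/\sup_{Q_n}|u-v|$, so that $|D|\le1$ on $Q_n$ and $|D(0)|>\theta$. By \eqref{eq:kato} and Step 2, a limit $w$ of $|D|$ satisfies $0\le w\le1$ and $\LL w\le0$ on $(-\infty,0]\times\RR^d$. Since $m>0$ this forces $w=0$, contradicting $w(0)\ge\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u_\eps,v_\eps$ be any two adapted classical solutions of \eqref{eq:moll} on $\OO$. We check Assumptions \ref{ass:box}--\ref{ass:blockprob} for $D=|u_\eps-v_\eps|$ and the dyadic $r_0\in[\eps,2\eps)$.

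To attach Gaussian data to a cylinder, we use a periodic white noise which agrees with the given noise on that cylinder and is independent of it elsewhere. The auxiliary noises for different cylinders are independent, and we add them all to the initial $\sigma$-algebra.

\smallskip
Assumption \ref{ass:box}: Let $z_0$ be a corner of an $r$-box at its final time. The function $r\,u_\eps(z_0+(r^2t,rx))$ is driven by a white noise of amplitude $\sqrt2\nu$, $\nu=r^{2-d/2}$, mollified at scale $\eps/r\le1$. We attach Gaussian data to $Q_4$ in the new variables, with $L=10$, $\varphi=0$ and $I=[-6,0]$. The rescaled function then solves \eqref{eq:E}, where it is defined in $Q_3$, with $f_0=r^3h$ and
\[
a=r^2(\mu-\mathfrak c_\eps)+b-c-m^2=-m^2+O\big(\nu^2\log\tfrac2r\big).
\]
Here the divergent parts cancel by scaling. So $|a|\le B_0$ for a constant $B_0$.

We call the box good if $\|\bX\|\le B_0+1$ and $[\bX]\le\varpi(B_0+1)$. At a point $z=(t,x)$ of a good box with $Q_{2r}(z)\subset\OO$, Proposition \ref{prop:det}.ii.\ gives $D(z)\lesssim1/r$ and
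\[
D(z)\le D(t-\tau r^2,x)+C\tau^{3/8}\sup_{Q_r(z)}D\qquad\text{for }\tau\le\tfrac14 .
\]
It remains to fix $\tau$ with $C\tau^{3/8}\le\frac14$.

\smallskip
Assumption \ref{ass:boxprob}: We have $\nu^2\le r$. By Proposition \ref{prop:stoch}.i., a box is bad with probability at most $K\ee^{-1/(Kr)}$ if $r$ is small, and hence for all $r$ after increasing $K$. The labels of the $r$-boxes have a dependency graph of bounded degree. Increasing $K$ once more gives the claim.

\smallskip
Assumption \ref{ass:block}: Let $\varphi=h/m^2$ and $B=B_*+1+2\|g\|_{L^2}$. Take $\theta$ from Theorem \ref{thm:frame}, take $n$ from Proposition \ref{prop:contr}, and set $R=n$ and $M_0=8n$. Given an interior block $\Bl$, we move $z_\Bl$ to the origin and attach Gaussian data to $Q_{2n+1}$, with $\nu=1$ and a large $L$. Then $u_\eps$ and $v_\eps$ solve \eqref{eq:E} on $Q_{2n}$ with $f_0=0$ and
\begin{equation}\label{eq:a}
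a=\mu-m^2-\mathfrak c_\eps+b-c=\Gamma(0)-C_\eps-\mathsf G(m)+O(1/N),
\end{equation}
where we used the gap equation \eqref{eq:gap}. For a small $\delta$ we set
\[
\bar X=X_\delta,\qquad\bar\bW=\bW_\delta,\qquad e_j=\xi(g_j),
\]
and we call $\Bl$ good if (G1)--(G4) hold. The assumption then follows from Propositions \ref{prop:det}.ii.\ and \ref{prop:contr}. Note that $K$, $\tau$ and $R$ do not depend on $L$ or $\delta$.

\smallskip
Assumption \ref{ass:blockprob}: Let $\mathfrak p'>0$. We first choose $L$ large. By \eqref{eq:a}, this makes $|a|$ as small as we please for all small $\eps$ and large $N$. It also makes the periodisation of $\zeta_j$ as close to $\zeta_j$ on $Q_{2n}$ as we please. Next we choose $\delta$ so small that mollification changes $\zeta_j$ equally little, and that, by Proposition \ref{prop:stoch}.iii., the first bound in (G2) fails with probability at most $\mathfrak p'/2$ for all $\eps\le\delta$ and all $N$.

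Now let $N\to\infty$. By Proposition \ref{prop:stoch}.ii., (G1) holds with probability tending to $1$. At fixed $\delta$, the law of large numbers over the $N$ components gives
\[
\bar q=|X_\delta|^2-b_\delta+c_\delta\to0,\qquad|e_j|\to\|g\|_{L^2},\qquad\ip{X_\delta}{e_j}\to\rho_\delta*\zeta_j^{\rm per}
\]
in probability, in the norms of (G2) and (G3). So for large $N$ and small $\eps$, (G1)--(G3) fail with probability at most $\mathfrak p'$. These conditions are independent for blocks whose cylinders $Q_{2n+1}(z_\Bl)$ are disjoint.

Condition (G4) is where adaptedness enters. The vector $\Phi(t_j,x)$ is measurable at time $t_j$, while $e_j$ is independent of the past at that time. Conditionally on this past, $\ip{\Phi(t_j,x)}{e_j}$ is a centred Gaussian of variance $|\Phi(t_j,x)|^2\|g\|_{L^2}^2/N$. Each inequality in (G4) thus fails with conditional probability at most $\mathfrak p'$ for large $N$. Consider one of these inequalities in $k$ blocks with disjoint cylinders. Blocks with the same final time use independent vectors $e_j$. Conditioning successively in time, we see that it fails in all of them with probability at most $(\mathfrak p')^k$.

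Split the blocks into boundedly many classes with disjoint cylinders. Let $J=J(n,d)$ be the number of pairs consisting of a class and a possible reason for failure. Among $k$ bad blocks, at least $k/J$ share such a pair. So $k$ given blocks are all bad with probability at most $J2^k(\mathfrak p')^{k/J}$. This is at most $\mathfrak p^k$ if $\mathfrak p'$ is small enough, which fixes $N_0$.

\smallskip
Theorem \ref{thm:frame} now gives, for $N\ge N_0$, $T\ge t_0$ and small $\eps$,
\begin{equation}\label{eq:local}
\Exp\Big[\mathbf 1_{\Omega_0}\sup_{Q_1(T,0)}|u_\eps-v_\eps|^p\Big]\lesssim_p\ee^{-\lambda_*T}.
\end{equation}
By Assumption \ref{ass:boxprob} and a union bound, all $r$-boxes meeting $\OO$ are good with probability tending to $1$ as $r\to0$, uniformly in $\eps\le r$. In particular $\Prob(\Omega_0)\to1$ as $\eps\to0$. On the same event, for fixed $r$, Proposition \ref{prop:det}.ii.\ bounds periodic solutions in $\C^{-s}$ for $t\ge4r^2$, uniformly in $\eps$. This excludes explosion.

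The $L^\infty$-norm is lower semicontinuous under convergence of distributions. Hence \eqref{eq:sync} follows from \eqref{eq:local} by Fatou's lemma and translation invariance.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:attr}]
For large $k\in\mathbb N$, periodise the restriction of $\xi$ to $[-2k,2k)^d$. Let $\eta^k$ be the resulting periodic solution started from $0$ at time $-4k$. Fix $(t,x)$. For large $k$, both $\eta^k$ and $\eta^{k+1}$ are solutions driven by $\xi$ on $[t-k,t]\times(x+[-k,k]^d)$. By \eqref{eq:local}, their difference at time $t$ is summable in $L^p(\Omega;L^\infty(B_1(x)))$. Let $\eta(t)$ be the limit of $\eta^k(t)$. It is measurable with respect to the past of $\xi$, and a diagonal argument shows that $\eta$ is a solution.

Let $u$ be a solution on $[0,T]\times[-T,T]^d$. The approximations of $\eta^k$ converge along every sequence $\eps\to0$, so \eqref{eq:local} applies to the pair $(u,\eta^k)$. Letting $k\to\infty$ gives the stated bound.

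After translation, this bound shows that $\eta$ is the only solution on all of $\RR\times\RR^d$. It is therefore covariant under time shifts and Euclidean motions of the noise, which gives stationarity and Euclidean invariance. Finally, for any stationary solution $u$ on $\RR^d$ we have $u(t)-\eta(t)\to0$ locally as $t\to\infty$, so the fixed-time laws agree.
\end{proof}

\begin{remark}
In the scalar theorem of \cite{GT20} the supremum over initial conditions is inside the expectation. In \eqref{eq:sync} it is outside, because (G4) does not cover initial conditions that depend on the future of the noise. Our argument gives no explicit value of $N_0$, and it does not treat small $N\ge2$.
\end{remark}

\appendix

\section{Local estimates uniform in the number of components}\label{app:det}

For a potential $\bW$ and $\HH$-valued functions $Y,G$ we write
\[
W\diamond(Y,G)=W\succ(Y+G)+W\prec Y+W\circ Y+c(Y+G),
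\]
so that $W\diamond(Y,0)=(W+c)Y$.

\begin{lemma}\label{lem:linear}
Let $|I|\le T$ and $\|\bW\|+\|U\|_{-s}\le B$. Let $G$ vanish at the initial time of $I$, and let $Y$ be the solution of
\[
(\partial_t-\Delta)Y+W\diamond(Y,G)+UY=F
\]
with zero initial value. With $E=\hn G_{1/4}+\|F\|_{-s}$ we have
\[
\hn Y_{\frac34}\lesssim_{B,T}E,\qquad\|W\diamond(Y,G)\|_{-1-\kappa}\lesssim_{B,T}\|\bW\|E .
\]
Moreover $Y$ is a Lipschitz function of $(\bW,U,G,F)$ on bounded sets, in the same norms.
\end{lemma}

\begin{proof}
Since $W$ is regular, the solution exists and the norms below are finite. Put $Y^\sharp=Y+\chi\succ(Y+G)$, and let $\mathsf A(t)=\hn Y_{3/4}+\|Y^\sharp\|_{6/5}$, with norms taken up to time $t$. We have $W\diamond(Y,G)=W\succ(Y+G)+\mathsf R$, where
\[
\mathsf R=W\prec Y+W\circ Y^\sharp-(W\circ\chi-c)(Y+G)-\mathrm{com}(W,\chi,Y+G)
\]
and $\mathrm{com}(W,\chi,f)=W\circ(\chi\succ f)-(W\circ\chi)f$. The paraproduct estimates and the commutator estimate of \cite{GIP15} give $\|\mathsf R\|_{-s}\lesssim\|\bW\|(\mathsf A+E)$.

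Let $\mathcal I$ be the Duhamel operator of the heat equation from the initial time $t_1$. If $f(t_1)=0$, then
\[
\|\mathcal I(W\succ f)-\chi\succ f\|_{\frac54-3\kappa}\lesssim\|\bW\|\hn f_{\frac14}.
\]
With $\mathcal IW$ in place of $\chi$ this is the usual commutator bound \cite{CC18,MW17}. The difference $\chi-\mathcal IW$ is the sum of $\mathcal I((\partial_t-\Delta)\chi-W)$, which is smoother than required, and $\ee^{(t-t_1)\Delta}\chi(t_1)$. The singularity of the latter is offset by $|f(t)|\le(t-t_1)^{1/8}\hn f_{1/4}$. Now
\[
Y^\sharp=\chi\succ(Y+G)-\mathcal I\big(W\succ(Y+G)\big)+\mathcal I(F-\mathsf R-UY),
\]
so Schauder's estimate gives $\hn Y_{4/5}+\|Y^\sharp\|_{5/4-3\kappa}\lesssim\mathsf A+E$. Both exponents exceed those in $\mathsf A$. By interpolation, $\mathsf A(t)\lesssim\sup_{t'\le t}\|Y(t')\|_{L^\infty}+E$. On the other hand,
\[
\|Y(t)\|_{L^\infty}\lesssim\int_{t_1}^t(t-t')^{-\frac{1+\kappa}2}\big(\mathsf A(t')+E\big)\,\dd t' .
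\]
Gronwall's lemma gives $\mathsf A\lesssim E$, and both bounds follow. Every term above is multilinear in $Y$, $Y^\sharp$, $U$, $G$, $F$ and the four components of $\|\bW\|$. The same estimates applied to differences give the Lipschitz bound.
\end{proof}

\begin{lemma}\label{lem:interior}
Let $\frac12\le\varrho'<\varrho\le2$ and $\|\bW\|+\|U\|_{-s}+\|V\|_{-s}\le B$. Let $D$ be a classical solution on $Q_\varrho$ of
\[
(\partial_t-\Delta+W+c+U)D=\mathcal N,
\]
where either $\mathcal N=0$, or $\mathcal N=-2\ip VDD-|D|^2V-|D|^2D$ and $|D|\le B$. Then, for any fixed smooth cutoff $\vartheta$ on $Q_\varrho$ vanishing outside $Q_{\varrho'}$,
\[
\hn D_{\frac34;Q_{\varrho'}}\lesssim\sup_{Q_\varrho}|D|,\qquad\|\vartheta(W+c)D\|_{-1-\kappa}\lesssim\|\bW\|\sup_{Q_\varrho}|D| .
\]
\end{lemma}

\begin{proof}
For $\varrho'\le\varrho_1<\varrho_2\le\varrho$, take $\vartheta$ equal to $1$ on $Q_{\varrho_1}$ and vanishing outside $Q_{\varrho_2}$. Lemma \ref{lem:linear} applies to $\vartheta D$, with $G=0$ and $F=\vartheta\mathcal N+D(\partial_t+\Delta)\vartheta-2\,\mathrm{div}(D\nabla\vartheta)$. Together with interpolation it gives
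\[
\hn D_{\frac34;Q_{\varrho_1}}\le C(\varrho_2-\varrho_1)^{-C}\hn D_{\frac35;Q_{\varrho_2}}\le\tfrac12\hn D_{\frac34;Q_{\varrho_2}}+C'(\varrho_2-\varrho_1)^{-C'}\sup_{Q_\varrho}|D| .
\]
The standard iteration over radii absorbs the first term. The second claim then follows from Lemma \ref{lem:linear}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:det}]
i. In terms of the remainder, \eqref{eq:E} reads $(\LL+a)Y+W\diamond(Y,-\Psi)=F(Y)$, where
\begin{align*}
F(Y)&=W\prec\Psi+(W\circ\Psi-cX)-(aX-f_0)+a\Psi-\Pi\Psi+2\Pi Y\\
&\quad-2\ip XYY-|Y|^2X-|Y-\Psi|^2(Y-\Psi).
\end{align*}
Let $[\bX]\le1$. On the ball $\hn Y_{3/4}\le\beta\le1$ we have $\|F(Y)\|_{-s}\lesssim_B[\bX]+\beta^2$, and the Lipschitz constant of $F$ is $\lesssim_B[\bX]+\beta$. Multiply $F$, and the argument $-\Psi$ of $\diamond$, by a cutoff in time which vanishes at $-T-1$ and equals $1$ on $[-T,0]$. Lemma \ref{lem:linear} and the contraction principle give the claim.

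ii. Take $u^0$ from i., with $T=4$, and put $D=u-u^0$. By \eqref{eq:diff}, $D$ solves the nonlinear equation of Lemma \ref{lem:interior} with $V=u^0$ and $U=m^2+a+U(X;u^0-X,u^0-X)$. Both are bounded in $\|\cdot\|_{-s}$.

Let $\mathfrak d(z)=\sup\{\varrho:Q_\varrho(z)\subset Q_2\}$, and let $\mathfrak d|D|$ attain its maximum $\Lambda$ at $z_*$. We show that $\Lambda\lesssim_B1$, and may assume that $\Lambda$ is large. Choose a dyadic $\ell$ with $1\le\ell|D(z_*)|<2$, so that $\ell\lesssim1/\Lambda$. Write $f^\ell(t,x)=f(z_*+(\ell^2t,\ell x))$. Then $\tilde D=\ell D^\ell$ satisfies $|\tilde D(0)|\ge1$, and $|\tilde D|\le4$ on $Q_{\Lambda/4}$. It solves the same equation with coefficients $\ell^2U^\ell$, $\ell V^\ell$ and the potential
\[
\bW_\ell=\big(\ell^2W^\ell,\ (1-\Delta_{-1})\chi^\ell,\ \ell^2c\big).
\]
Rescaling shifts the Littlewood--Paley blocks. The resonant product of the first two entries therefore differs from $\ell^2(W\circ\chi)^\ell$ only by low-frequency terms, which are $O(\ell^{2-2\kappa})$. It follows that
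\[
\|\bW_\ell\|+\|\ell^2U^\ell\|_{-s}+\|\ell V^\ell\|_{-s}\lesssim\ell^{1/3}.
\]

Apply Lemma \ref{lem:interior} on the unit cylinders in $Q_{\Lambda/4}$. It bounds $\tilde D$ locally in $\hn\cdot_{3/4}$, and it shows that $(\partial_t-\Delta)\tilde D+|\tilde D|^2\tilde D$ is locally $O(\ell^{1/3})$ in $\|\cdot\|_{-1-\kappa}$. By Kato's inequality, $w=|\rho_\delta*\tilde D|$ satisfies
\[
(\partial_t-\Delta)w+w^3\le E:=C\big(\delta^{3/4}+\ell^{1/3}\delta^{-2}\big)\qquad\text{on }Q_{\Lambda/8}.
\]
Comparison with a supersolution that blows up on the parabolic boundary, as in \cite{MW20}, gives $w(0)\lesssim\Lambda^{-1}+E^{1/3}$. Also $w(0)\ge1-C\delta^{3/4}$. For a small fixed $\delta$ these bounds are incompatible when $\Lambda$ is large. Hence $\Lambda\lesssim_B1$.

Thus $D$ is bounded on $Q_{3/2}$, and Lemma \ref{lem:interior} bounds $\hn{Y_u}_{3/4;Q_{5/4}}$. The same holds for $v$. The coefficient $U$ in \eqref{eq:diff} is therefore bounded in $\|\cdot\|_{-s}$ near $Q_1$, and the linear case of Lemma \ref{lem:interior} gives the estimate on $u-v$.
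\end{proof}

\section{Bounds on the Gaussian data}\label{app:stoch}

We use the following form of the scalar estimates in \cite{MWX17}; see also \cite{CC18}, and \cite{GH19} for uniformity in the volume. For $N=1$, $\varphi=0$ and $\nu=1$, consider the diagrams
\begin{equation}\label{eq:diagrams}
Z,\qquad W,\qquad\Psi,\qquad Z\circ\Psi,\qquad W\circ\chi-c,\qquad W\circ\Psi-cZ .
\end{equation}
The value at a point of the $j$-th Littlewood--Paley block of a diagram is a finite sum of multiple Wiener integrals, one for each pattern of Wick pairings. Their kernels $\mathsf K$, before symmetrisation, satisfy $\|\mathsf K\|_{L^2}\lesssim2^{-j\alpha}$ for every $\alpha$ below $-\frac12,-1,\frac12,0,0,-\frac12$ respectively, uniformly in $\eps$ and $L\ge1$. A time increment gains a factor $|t-t'|^{\beta/2}2^{j\beta}$ for $\beta\in[0,1)$, and the kernels converge in these bounds as $\eps\to0$. For $d=2$ the same bounds hold with room to spare.

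\begin{proof}[Proof of Proposition \ref{prop:stoch}]
\textit{Step 1}: Let $\varphi=0$ and $\nu=1$. By the choice of $b$,
\[
W={:}\ip ZZ{:}+2\,{:}Z\otimes Z{:},\qquad\LL\Psi={:}\ip ZZZ{:}\,.
\]
In \eqref{eq:diagrams} we now read $Z\circ\Psi$ as the resonant part of either $\ip Z\Psi$ or $Z\otimes\Psi$. A direct computation gives $\Exp[W(z)W(z')]=6(N+2)N^{-2}\Gamma(z-z')^2$. As $W$ is the derivative of $\LL\Psi$ with respect to $Z$, the same expression results from pairing two legs of $W(z)$ with two legs of $\LL\Psi(z')$. So the constant $c$ in \eqref{eq:gauss} performs exactly the two subtractions of the scalar case.

Expand each diagram by Wick's theorem. A pairing either closes a loop of component indices, which gives a factor $1$, or does not, which gives a factor $1/N$. Thus each diagram is a sum of boundedly many terms
\[
N^{-k_0}\int\mathsf K\ {:}\xi\otimes\dots\otimes\xi{:}\,,
\]
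in which $k_1$ pairs of tensor factors are contracted by $\ip\cdot\cdot$ and $k_2\le2$ factors remain free. Here $k_0\ge0$, and $\mathsf K$ is a constant multiple of one of the scalar kernels. We measure such a term in the Hilbert space $\HH^{\otimes k_2}$. For $k_2=2$ this is the Hilbert--Schmidt norm, which dominates the operator norm.

The tensor $\delta_{ii'}/N$ has Euclidean norm $N^{-1/2}$. By the It\^o isometry, the second moment of the term is
\begin{equation}\label{eq:second}
\lesssim N^{-2k_0-k_1}\|\mathsf K\|_{L^2}^2 .
\end{equation}
Hypercontractivity and Kolmogorov's criterion hold for Hilbert-valued variables with constants independent of the dimension. Hence a diagram of degree $k$ in the noise has $L^p(\Omega)$-norm $\lesssim_{L,I}p^{k/2}$ in the scalar function spaces, and it converges as $\eps\to0$, both uniformly in $N$. The remaining quantities in $\|\bX\|$ and $[\bX]$ are controlled by \eqref{eq:diagrams} through the Schauder and paraproduct estimates. For $\Pi\Psi$ one also uses the commutator estimate, as for the product $Z\Psi^2$ in \cite{MW17}.

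This proves iii.\ for $\varphi=0$. It also proves i., since a diagram of degree $k$ scales like $\nu^k$ and we may take $p$ to be a small multiple of $\nu^{-2}$ in Markov's inequality.

\textit{Step 2}: We prove ii.\ for $\varphi=0$. Every diagram containing $\Psi$ contains the Wick-ordered pair $\ip ZZ$ from $\LL\Psi$. Either this pair survives, so that $k_1\ge1$, or one of its legs is paired outside it, so that $k_0\ge1$. By \eqref{eq:second}, $[\bX_\eps]\to0$.

For the same reason, only terms with $k_0=k_1=0$ contribute to $\|\bX_\eps\|$ in the limit. Let $\mathsf T$ be the value at one point of one block of such a term. In the Wick expansions of $\Exp|\mathsf T|^2$ and $\Exp|\mathsf T|^4$, the pairing which closes each scalar product on itself gives $\|\mathsf K\|_{L^2}^2$ and $\|\mathsf K\|_{L^2}^4$ respectively. Every other pairing has fewer loops and so carries a factor $1/N$, while its integral is no larger by the Cauchy--Schwarz inequality. Therefore $|\mathsf T|-\|\mathsf K\|_{L^2}\to0$ in probability, uniformly in $\eps$.

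By Step 1, applied with slightly larger regularity exponents, the high-frequency tails and the moduli of continuity are tight uniformly in $N$ and $\eps$. Outside an event of arbitrarily small probability, each norm is thus within $1$ of a maximum over finitely many blocks and points. It is therefore asymptotically at most $2+\sup_j2^{j\alpha}\|\mathsf K\|_{L^2}$. This bound does not depend on $L$ or $I$.

\textit{Step 3}: Let $\varphi$ be arbitrary, and mark the objects of Steps 1 and 2 by a subscript $Z$. Then $W=W_Z+U_0$ and $\Psi=\Psi_Z+\Theta$, where
\[
U_0=2\ip Z\varphi+2(Z\otimes\varphi+\varphi\otimes Z+\varphi\otimes\varphi),\qquad\Theta=\chi_Z\varphi+2\varphi\,\LL^{-1}\ip Z\varphi .
\]
The new resonant products in $W\circ\chi$ have positive total regularity. This gives iii.\ and the bound on $\|\bX_\eps\|$.

If a random operator $\mathsf T$ has an $O(N)$-invariant law, then $\Exp|\mathsf T\varphi|^2=N^{-1}|\varphi|^2\,\Exp\|\mathsf T\|_{\rm HS}^2$. The terms of $W_Z$ and $W_Z\circ\chi_Z-c$ with $k_2=0$ have $k_0+k_1\ge1$. Hence $\chi_Z\varphi$ and $(W_Z\circ\chi_Z-c)\varphi$ tend to $0$, and so does $\ip Z\varphi$, which has the law of $N^{-1/2}|\varphi|Z_1$. In particular $\hn\Theta_{1-\kappa}\to0$. Finally,
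\begin{align*}
W\circ\Psi-cX&=(W_Z\circ\Psi_Z-cZ)+(W_Z\circ\chi_Z-c)\varphi\\
&\quad+2W_Z\circ\big(\varphi\,\LL^{-1}\ip Z\varphi\big)+U_0\circ\Psi_Z+U_0\circ\Theta .
\end{align*}
The term $U_0\circ\Psi_Z$ is a linear expression in $\Psi_Z$ and the two versions of $Z\circ\Psi_Z$. So every term on the right tends to $0$. The other parts of $[\bX_\eps]$ tend to $0$ by the product and commutator estimates, which completes the proof of ii.
\end{proof}

\end{document}
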